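\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbf R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{Decay and modified scattering of small solutions of the defocusing
NLS on the line with $p>2$ and with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that small solutions of the defocusing pure power Nonlinear
Schr\"odinger equation in $\R$ decay like $t^{-1/2}$, and scatter up to a phase
correction, for all exponents $2<p\le 3$. The equation contains a generic
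Schwartz potential without eigenvalues, or no potential. The known ranges were
$p\ge3$ with a potential and $p>13/5$ without. The proof rests on an energy
which is minimized, at each time, over the ways of writing the solution as a
phase factor times a complex amplitude.
\end{abstract}

\section{Introduction}

We study the large time behavior of the solutions of
\begin{equation}\label{eq:NLS}
(i\partial_t+\triangle_V)u+\lambda|u|^{p-1}u=0,\qquad t\ge1,\quad x\in\R,
\qquad u(1)=u_0,
\end{equation}
where $\triangle_V=\partial_x^2-V(x)$ and $\lambda\in\R\setminus\{0\}$. The
question is for which $p$ a localized datum of small size $\epsilon$ produces
a solution with
\begin{equation}\label{eq:decay}
\|u(t)\|_{L^\infty}\le C_0\,\epsilon\,t^{-\frac12}.
\end{equation}

Let us start from the case $V=0$. For $p>3$, estimate \eqref{eq:decay} and
scattering go back to McKean and Shatah \cite{MS}. For $p\le3$ nonzero
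solutions are not asymptotically free, see Barab \cite{B}. For $p=3$,
Hayashi and Naumkin \cite{HN} proved \eqref{eq:decay} and scattering with a
logarithmic phase correction. For $p<3$ the correction is a power of $t$, and
the Gronwall argument for the weighted norms used in these papers breaks down.
In that range modified wave operators were constructed by Shen and Wu
\cite{SW}. The initial value problem was treated in the recent preprint
\cite{IV}, which obtains modified scattering for small data when $\lambda<0$
and $13/5<p<3$, by means of a modified energy involving two derivatives of the
profile.

For $V\ne0$, Cuccagna, Georgiev and Visciglia \cite{CGV} worked under the
following hypothesis.
\begin{itemize}
\item[(H)] $V$ is real and belongs to the Schwartz class, $\triangle_V$ has no
eigenvalues, and $V$ is generic: the equation $\triangle_V\psi=0$ has no
nonzero bounded solution (equivalently, the transmission coefficient vanishes
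at zero energy).
\end{itemize}
Set $\|u\|_{\Sigma_s}^2=\|u\|_{H^s}^2+\||x|^su\|_{L^2}^2$. The main theorem of
\cite{CGV} gives \eqref{eq:decay} and scattering in $L^2$ for $p>3$ and data
small in $\Sigma_s$, $s>1/2$. The exponent $p=3$ was reached by Delort
\cite{De}, Naumkin \cite{N} and Germain, Pusateri and Rousset \cite{GPR}.
For wider classes of potentials, still with $p=3$, see \cite{CP1,CP2,St,Po}.
We know of no proof of \eqref{eq:decay} with $V\neq0$ and $p<3$.

Here we lower the exponent in \cite{CGV} from $p>3$ to $p>2$ for the
defocusing equation.

\begin{theorem}\label{thm:main}
Let $V$ satisfy (H), or let $V=0$. Let $\lambda<0$ and $2<p\le3$. There are
$\epsilon_0>0$ and $C_0>0$ such that, whenever
$\|u_0\|_{\Sigma_2}\le\epsilon<\epsilon_0$, the solution of \eqref{eq:NLS}
obeys \eqref{eq:decay} for all $t\ge1$. Moreover, there is $u_+$ with
$\|u_+\|_{L^2}=\|u_0\|_{L^2}$ such that
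\begin{gather}
\lim_{t\to+\infty}\|u(t)-e^{i\Theta(t)}e^{it\triangle}u_+\|_{L^2}=0,\qquad
\Theta(t,x)=\lambda\int_1^t\Big|u\Big(\tau,\frac{\tau x}{t}\Big)\Big|^{p-1}d\tau,
\label{eq:scatt}\\
\sup_{x\in\R}\Big|\,2t|u(t,x)|^2-\Big|\widehat u_+\Big(\frac{x}{2t}\Big)\Big|^2\Big|
\le C_0\,\epsilon^2\,t^{-\frac18}.\label{eq:modulus}
\end{gather}
If $p>9/4$, then after multiplying $\widehat u_+$ by a function of modulus one
we can replace $\Theta$ by
$\lambda|\widehat u_+(x/2t)|^{p-1}\int_1^t(2\tau)^{-\frac{p-1}2}d\tau$.
\end{theorem}

Combined with \cite{CGV,MS}, this gives \eqref{eq:decay} for every $p>2$ in the
defocusing case. By \eqref{eq:modulus}, the rate $t^{-1/2}$ is attained by
every nonzero solution in Theorem \ref{thm:main}. For $2<p\le13/5$ the theorem
appears to be new also when $V=0$.

The exponent $2$ has a heuristic explanation. At distance $\sqrt t$ from a ray
on which $\widehat u_+(x/2t)$ has a simple zero, $|u|$ has size $\epsilon/t$.
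Thus $|u|^{p-1}$ is integrable in time there exactly when $p>2$. For generic
$V$ one expects a zero on the ray $x=0$. We prove nothing for $p\le2$ or for
$\lambda>0$, and we do not claim that $\Sigma_2$ is the largest possible space.

We work with the profile $v$ given by
$u=t^{-1/2}e^{ix^2/4t}v(t,x/t)$, and write $v=e^{i\Phi}a$ with $\Phi$ real and
$a$ complex. Decompositions of this type were used in long range scattering by
Ginibre and Velo \cite{GV}. Grenier \cite{Gr} observed, for the semiclassical
limit, that if $\Phi$ solves the eikonal equation then the system for
$(a,\Phi_y)$ can be symmetrized. The top order part of our energy, and the
cancellation it produces, come from his symmetrizer. This is where we need
$\lambda<0$.

Two obstacles remain. First, the symmetrizer depends on $|a|^2$, and its time
derivative is not controlled by the $H^2$ norm of $a$. For this reason we do not
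prescribe $\Phi$ by an evolution equation, but minimize the energy over $\Phi$
at each time. The Euler--Lagrange equation supplies the missing regularity,
and the eikonal equation serves only to build a competitor. Second, the
symmetrizer degenerates at the zeros of $v$. We regularize it at a level
$\theta(t)$ slightly above $t^{-1/2}$, and add a quartic term to the energy. A
Hardy type inequality with the right constant shows that this term grows
essentially like $1/\theta$, which suffices for all $p>2$. Finally, as in
\cite{CGV}, the potential is built into the operator that measures the
regularity of the profile. The resulting commutator $2V+xV'$ is handled by
local smoothing.

As for notation, $A\lesssim B$ stands for $A\le CB$ with $C$ depending only on
$V$, $p$ and the number $\delta$ fixed in Sect.~\ref{sec:def}. We write
$\triangle=\partial_x^2$, $\jb x=\sqrt{1+x^2}$ and
$\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f\,dx$. The norm and scalar
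product of $L^2(\R)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

\section{Definition of the energy $\cE(t)$}\label{sec:def}

Let $\alpha=(p-1)/2$. Fix $0<\delta\le(p-2)/64$, so that
$\frac12+32\delta\le\alpha\le1$, and set
\[
\beta=\tfrac12-\delta,\qquad \theta=t^{-\frac12+2\delta},\qquad
\omega=t^{2\alpha-2-4\delta},\qquad \mu=t^{\frac32\delta}.
\]
The a priori estimates concern nonzero solutions
$u\in C^\infty([T_0,T_1],\mathcal S(\R))$, with $T_0\ge1$, of the regularized
equation
\begin{equation}\label{eq:reg}
(i\partial_t+\triangle_V)u=\gamma(|u|^2+\varsigma)^\alpha u,\qquad
0<\gamma\le1,\quad 0<\varsigma\le T_1^{-2}.
\end{equation}
They will be uniform in $\gamma$, $\varsigma$, $T_0$ and $T_1$. Define $v$ by
the unitary change of variables
\begin{equation}\label{eq:profile}
u(t,x)=t^{-\frac12}e^{\frac{ix^2}{4t}}v(t,y),\qquad x=ty.
\end{equation}
From now on $x$ and $y$ are related in this way, and a dot denotes
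$t^2\partial_t$. Then \eqref{eq:reg} becomes
\begin{equation}\label{eq:v}
i\dot v=Lv+g\,n\,v,\qquad L=-\partial_y^2+q,
\end{equation}
where
\[
q=t^2V(ty),\qquad g=\gamma t^{2-\alpha},\qquad \rho=|v|^2,\qquad
n=(\rho+\varsigma t)^\alpha.
\]
The operator $L$ corresponds to $|J_V(t)|^2$ in \cite{CGV}. Note that
$\dot q=t^3V_1(x)$ with $V_1=2V+xV'$, and that $\varsigma t\le\theta^2$. We set
\[
r=(\rho+\theta^2)^{\frac12},\qquad m=\frac{r^{2-2\alpha}}{2\alpha g}.
\]

We call a real function $U(y)$ \emph{admissible} if $U_y\in H^1(\R)$ and, in
case $V\ne0$, also $U(0)=0$. For such $U$ let
\[
\Phi=\int_0^yU,\qquad a=e^{-i\Phi}v,\qquad w=La.
\]
Then $|a|^2=\rho$, $a_{yy}=qa-w$ and
\begin{equation}\label{eq:gauge}
e^{-i\Phi}v_y=a_y+iUa,\qquad e^{-i\Phi}Lv=w-2iUa_y-iU_ya+U^2a.
\end{equation}
The energy is
\begin{equation}\label{eq:energy}
\begin{aligned}
E(t,U)&=\int\Big(|w|^2+mU_{yy}^2+\omega U_y^2+\delta^2\frac{|a_y|^4}{r^2}\Big)dy,\\
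\cE(t)&=\inf\{E(t,U):U\text{ admissible}\}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:min}
The infimum is attained, and $\cE$ is Lipschitz on $[T_0,T_1]$. Every
minimizer $U$ is bounded, satisfies $U_y\in H^2$, and solves
\begin{equation}\label{eq:EL}
(mU_{yy})_y=\omega U_y+P+\int_y^{\pm\infty}Q\qquad\text{for }\pm y>0,
\end{equation}
where $|P|\le r|w|$ and $|Q|\le2|a_y|\,(|w|+|a_y|^2/r)$.
\end{lemma}

\begin{proof}
In this proof constants may depend on the solution. The sets of admissible $U$
with $E(t,U)\le E(t,0)$ are bounded for the norm $|U(0)|+\|U_y\|_{H^1}$,
uniformly in $t$. When $V=0$, the bound on $U(0)$ comes from the quartic term,
since $|a_y|=|v_y-iUv|$ and $v(t)\ne0$. On bounded sets we have
$|U|\le C\jb y^{1/2}$ and $|U_y|\le C$, so $a$, $a_y$ and $w$ are rapidly
decreasing. Hence on these sets $E$ is weakly lower semicontinuous in $U$ and
uniformly Lipschitz in $t$. This proves the first assertion.

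Let $\varphi(0)=0$ and $\varphi_y\in H^1$. Up to a phase rotation, which does not
affect $E$, the variations of $w$ and $a_y$ in the direction $\varphi$ are
$i\varphi_ya+2i\varphi a_y$ and $-i\varphi a$. So at a minimizer
\[
\int\big(mU_{yy}\varphi_{yy}+\omega U_y\varphi_y+P\varphi_y+Q\varphi\big)dy=0,
\]
with $P=\re(ia\bar w)$ and
$Q=2\re(ia_y\bar w)-2\delta^2r^{-2}|a_y|^2\re(ia\bar a_y)$. Writing
$\varphi=\int_0^y\varphi_y$ gives \eqref{eq:EL}. This is a coercive second
order equation for $U_y$, with smooth bounded coefficients and a bounded,
rapidly decreasing source. Therefore $U_y\in H^2$ and $\jb yU_y\in L^2$, and
$U$ is bounded.
\end{proof}

\section{Properties of the minimizer}\label{sec:prop}

In Sects.~\ref{sec:prop}, \ref{sec:spec} and \ref{sec:energy} we assume that
\begin{equation}\label{eq:boot}
\|v(t)\|\le1,\qquad\|v(t)\|_{L^\infty}\le1,\qquad\cE(t)\le t^\beta
\qquad\text{on }[T_0,T_1],
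\end{equation}
and $U$, $a$, $w$ refer to a minimizer at time $t$. In particular
$t^{-1/2}\le\theta\le r\le\sqrt2$.

Genericity forces the profile to be very small near the origin.

\begin{lemma}\label{lem:origin}
Under Hypothesis (H) we have
\begin{equation}\label{eq:origin}
|a_y|+\frac{|a|}{|y|+1/t}\lesssim\mu+t^{\frac14}|y|^{\frac12}.
\end{equation}
In particular $|a_y|+t|a|\lesssim\mu\jb x^2$.
\end{lemma}

The proof is in Sect.~\ref{sec:spec}. The lemma is used only for terms which
are absent when $V=0$. Next we set
\[
G=|w|+\frac{|a_y|^2}{r}+\frac{|q|\rho}{r}.
\]

\begin{lemma}\label{lem:bounds}
We have $|\rho_{yy}|\lesssim rG$ and
\begin{gather}
\|q\rho/r\|\lesssim t^\delta,\qquad\|G\|\lesssim t^{\frac\beta2},\qquad
\|a_y\|\lesssim t^{\frac18},\label{eq:b1}\\
|a_y|\lesssim t^{\frac16+\delta},\qquad
\frac{|a_y|^2}{r^2}+\frac{|a_y|}{\sqrt m}\lesssim t^{1-\delta},\label{eq:b2}\\
\|U_y\|\lesssim t^{\frac54-\alpha+2\delta},\qquad
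|U_y|\lesssim t^{1-24\delta},\label{eq:b3}\\
\sqrt m\,|U_{yy}|\lesssim t^{1-2\delta}\,r.\label{eq:b4}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $\rho_{yy}$ follows from
\begin{equation}\label{eq:rhoyy}
\rho_{yy}=2|a_y|^2+2q\rho-2\re(\bar aw).
\end{equation}
By Lemma \ref{lem:origin}, $|q|\rho\lesssim\mu^2\jb x^{-2}$. Hence
$\|q\rho/r\|\lesssim\mu^2t^{-1/2}/\theta=t^\delta$, and the bound on $G$
follows from \eqref{eq:boot}. Also
$\|a_y\|^2=\langle w,a\rangle-\int q\rho\lesssim t^{1/4}$.

Since $|r_y|\le|a_y|$, integrating the derivative of $|a_y|^3/r$ gives
\[
\sup_y\frac{|a_y|^3}{r}\le\int\Big(3\frac{|a_y|^2}{r}(|w|+|qa|)
+\frac{|a_y|^4}{r^2}\Big)dy\lesssim t^\beta+\frac{\mu^3}{\theta}
\lesssim t^{\frac12+\frac52\delta}.
\]
Dividing by $r^2\ge\theta^2$ we get $|a_y/r|^3\lesssim t^{\frac32(1-\delta)}$.
We also get $|a_y|\lesssim t^{\frac16+\delta}r^{\frac13}$. Moreover
\begin{equation}\label{eq:m}
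m^{-\frac12}\lesssim t^{1-\frac\alpha2}r^{\alpha-1}\le t^{\frac32-\alpha}.
\end{equation}
Thus $|a_y|/\sqrt m\lesssim t^{\frac76-\frac\alpha2+\delta}r^{\alpha-\frac23}$.
This is $O(t^{\frac32-\alpha+\delta})$ if $\alpha\le\frac23$ and
$O(t^{\frac56+\delta})$ otherwise, which proves \eqref{eq:b2}.

By \eqref{eq:boot} and \eqref{eq:m}, $\|U_y\|\le\omega^{-1/2}t^{1/4}$ and
$\|U_{yy}\|\lesssim t^{\frac74-\alpha}$. Hence
$|U_y|\le\|U_y\|^{1/2}\|U_{yy}\|^{1/2}\lesssim t^{\frac32-\alpha+\delta}$, and
\eqref{eq:b3} follows.

For \eqref{eq:b4} we use the minimality of $U$. Let $I$ be an interval of
length $t^{-1/2}$ lying on one side of the origin. Since
$|r_y|\le|a_y|\lesssim t^{1/2}r$, the functions $r$ and $m$ are comparable to
constants on $I$, and $\|Q\|_{L^1(I)}\lesssim t^{1/4}r\|G\|$. So by
\eqref{eq:EL}, on $I$ the function $(mU_{yy})_y$ is the sum of a constant and of
a function $B$ with $\|B\|_{L^2(I)}\lesssim(r+\sqrt\omega)t^{1/4}$. Then
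$mU_{yy}$ differs from an affine function by at most $\|B\|_{L^1(I)}$, whence
\[
\sup_I|mU_{yy}|\lesssim t^{\frac14}\|mU_{yy}\|_{L^2(I)}+\|B\|_{L^1(I)}
\lesssim t^{\frac12}\sqrt m+r+\sqrt\omega.
\]
By \eqref{eq:m}, $\sqrt\omega\lesssim t^{1/2}\sqrt m$. Dividing by $r\sqrt m$,
we find
$\sqrt m|U_{yy}|/r\lesssim t^{1/2}/\theta+m^{-1/2}\lesssim t^{1-2\delta}$.
\end{proof}

We can now state the main estimate. Let $N(t)=\|\jb{ty}^{-2}Lv(t)\|$ if
$V\ne0$, and $N=0$ if $V=0$.

\begin{proposition}\label{prop:energy}
For almost every $t\in[T_0,T_1]$,
\begin{equation}\label{eq:dE}
\frac{d\cE}{dt}\le\Big(\beta-\frac\delta4\Big)t^{\beta-1}
+Ct^{\beta-1-\delta}+Ct^{-\frac12}\mu N(t).
\end{equation}
\end{proposition}

The proof is deferred to Sect.~\ref{sec:energy}.

\section{Spectral theory for $\triangle_V$ and local estimates}\label{sec:spec}

Throughout this section $V$ satisfies (H). We use the following facts from
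\cite[Sect.~2]{DT}. For $\im k\ge0$, the equation $-\triangle_Vf=k^2f$ has Jost
solutions $f_\pm=e^{\pm ikx}h_\pm(x,k)$, with $h_\pm\to1$ as $x\to\pm\infty$ and
\begin{equation}\label{eq:Jost}
|h_\pm|\lesssim1+\max(0,\mp x),\qquad
|\partial_xh_\pm|\lesssim\Big|\int_x^{\pm\infty}\jb{x'}|V(x')|\,dx'\Big|.
\end{equation}
Their Wronskian $W(k)$ is continuous, and $|W(k)|/|k|\to2$ as $|k|\to\infty$.
It vanishes only when $k^2$ is an eigenvalue, or when $k=0$ and $V$ is not
generic. Hence $|W(k)|\gtrsim1+|k|$ under (H).

\begin{proof}[Proof of Lemma \ref{lem:origin}]
Let $A(x)=a(x/t)$ and $\mu_0=1+t(|A(0)|+|A'(0)|)$. We have $A''=VA-F$, where
$F=t^{-2}w(x/t)$ satisfies $\|F\|\le t^{-5/4}$. Since $\jb xV\in L^1$,
Gronwall's lemma gives $|A'(x)|\lesssim\mu_0/t+|x|^{1/2}\|F\|$. Integrating
once more, we obtain \eqref{eq:origin} with $\mu_0$ in place of $\mu$.

It remains to show that $\mu_0\lesssim\mu$. For $|y|\le2t^{-1/2}$ the estimate
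just proved gives $r\lesssim\theta\mu_0$. By the quartic term in
\eqref{eq:energy}, there are points $y_\pm\in\pm[t^{-1/2},2t^{-1/2}]$ with
\begin{equation}\label{eq:ypm}
|a_y(y_\pm)|^4\lesssim t^{\frac12+\beta}\theta^2\mu_0^2=\mu^2\mu_0^2.
\end{equation}
Put $\psi_\pm=f_\pm(\cdot,0)$ and $\Omega_\pm=A'\psi_\pm-A\psi_\pm'$, so that
$\Omega_\pm'=-F\psi_\pm$. By \eqref{eq:Jost}, $\psi_\pm$ is bounded for
$\pm x\ge0$ and $|\psi_\pm'(ty_\pm)|\lesssim1/t$. As $|A|\le1$, integration
between $0$ and $ty_\pm$ gives $t|\Omega_\pm(0)|\lesssim1+|a_y(y_\pm)|$. Since
$W(0)\ne0$, we have $|A(0)|+|A'(0)|\lesssim|\Omega_+(0)|+|\Omega_-(0)|$. So
$\mu_0\lesssim1+(\mu\mu_0)^{1/2}$ by \eqref{eq:ypm}, and therefore
$\mu_0\lesssim\mu$.
\end{proof}

The next lemma is a standard smoothing estimate, compare \cite{Mi}.

\begin{lemma}\label{lem:smooth}
Let $Y$ be a smooth Schwartz valued solution of
$(i\partial_t+\triangle_V)Y=F_1+\partial_xF_2+F_3$ on an interval $[T,T']$. Then
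\[
\|\jb x^{-2}Y\|_{L^2_tL^2_x}\lesssim\|Y(T)\|+\|F_1\|_{L^1_xL^2_t}
+\|F_2\|_{L^1_xL^2_t}+\|F_3\|_{L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}
For $\im k>0$ the kernel of $(-\triangle_V-k^2)^{-1}$ is, up to sign,
\[
K(x,x')=f_+(\max(x,x'),k)\,f_-(\min(x,x'),k)/W(k).
\]
By \eqref{eq:Jost}, $|K|+|\partial_{x'}K|\lesssim\jb x$ uniformly in $x'$ and
$k$. The estimate for $F_1$ and $F_2$ follows by extending them by zero, taking
the Fourier--Laplace transform in time, and using Plancherel's theorem and
Minkowski's inequality. The same bound shows that
$\jb x^{-2}(-\triangle_V-k^2)^{-1}\jb x^{-2}$ is uniformly bounded on $L^2$. By
Kato's theorem \cite{K} this implies
$\|\jb x^{-2}e^{it\triangle_V}f\|_{L^2_tL^2_x}\lesssim\|f\|$, which takes care
of $Y(T)$ and $F_3$.
\end{proof}

We apply it in a region slightly larger than $|x|\le\sqrt t$, where the
nonlinearity is still weak.

\begin{lemma}\label{lem:N}
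If $[T,T']\subset[T_0,T_1]$ and $T'\le2T$, then
$\|N\|_{L^2(T,T')}\lesssim T^{\frac12-4\delta}$.
\end{lemma}

\begin{proof}
Let $\kappa=8\delta$ and $J=\{|y|\le2t^{-\frac12+\kappa}\}$. By
\eqref{eq:origin}, \eqref{eq:b3} and $U(0)=0$, on $J$ we have
\[
|a_y|\lesssim t^\kappa,\qquad r\lesssim t^{-\frac12+2\kappa},\qquad
|U_y|\lesssim t^{1-3\kappa},\qquad|U|\lesssim t^{\frac12-2\kappa}.
\]
Then \eqref{eq:gauge} gives $|v_y|\lesssim t^\kappa$ and
$|Lv|\le|w|+Ct^{\frac12-\kappa}$ on $J$. Hence
\begin{equation}\label{eq:LvJ}
\|Lv\|_{L^2(J)}\lesssim t^{\frac14}.
\end{equation}
On the whole line, $|U_y|\lesssim t$, $|U|\lesssim|x|$ and Lemma
\ref{lem:origin} give
\begin{equation}\label{eq:wLv}
|e^{-i\Phi}Lv-w|\lesssim\mu\jb x^4,\qquad
|e^{-i\Phi}Lv-w|\lesssim|x||a_y|+(t+U^2)|a|.
\end{equation}

Since $2\alpha\ge1$, $|v|\le1$ and $|v_{yy}|\le|Lv|+|qv|$, we have
\[
|L(nv)|=|nLv-2n_yv_y-n_{yy}v|\lesssim r|Lv|+|v_y|^2+|q|\rho.
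\]
Consequently
\begin{equation}\label{eq:Lnv}
t^{-\alpha}\|L(nv)\|_{L^2(J)}\lesssim t^{-\alpha-\frac14+3\kappa}\le t^{-\frac34}.
\end{equation}
Let $Z(t,x)$ and $S(t,x)$ be the images of $Lv$ and
$\gamma t^{-\alpha}L(nv)$ under \eqref{eq:profile}. Applying $L$ to
\eqref{eq:v}, we obtain $(i\partial_t+\triangle_V)Z=itV_1u+S$. Let $\chi$ be a
smooth cutoff at scale $X=T^{\frac12+\kappa}$, equal to $1$ for $|x|\le X$ and
supported in $|x|\le2X$. Its support corresponds to a subset of $J$, and
\[
(i\partial_t+\triangle_V)(\chi Z)=(it\chi V_1u-\chi''Z)+2\partial_x(\chi'Z)+\chi S.
\]
By \eqref{eq:LvJ} and \eqref{eq:Lnv},
$\|\chi Z(T)\|+\|\chi S\|_{L^1_tL^2_x}\lesssim T^{1/4}$. Lemma \ref{lem:origin}
gives $|tV_1u|\lesssim\mu t^{-1/2}\jb x^{-2}$, so this term is
$O(T^{3\delta/2})$ in $L^1_xL^2_t$. By the Cauchy--Schwarz inequality in $x$,
\[
\|\chi'Z\|_{L^1_xL^2_t}+\|\chi''Z\|_{L^1_xL^2_t}
\lesssim X^{-\frac12}T^{\frac12}T^{\frac14}=T^{\frac12-4\delta}.
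\]
Thus $\|\jb x^{-2}\chi Z\|_{L^2_tL^2_x}\lesssim T^{\frac12-4\delta}$ by Lemma
\ref{lem:smooth}.

For $|x|\ge X$ we use the second bound in \eqref{eq:wLv}, together with
$U^2\le|y|\|U_y\|^2\lesssim t^{1/2}|x|$. This gives
$\jb x^{-2}|Lv|\lesssim T^{-1}|w|+T^{-1/2}|a_y|+T^{-\kappa}|a|$. The right hand
side is $O(T^{-\kappa})$ in $L^2_y$, so this region contributes
$O(T^{\frac12-8\delta})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first close the a priori estimates.

\begin{lemma}\label{lem:close}
Let $T_0$ be sufficiently large, depending only on $V$, $p$ and $\delta$. If a
solution of \eqref{eq:reg} satisfies
\begin{equation}\label{eq:start}
\|v(T_0)\|_{H^1}<1,\qquad\|v(T_0)\|_{L^\infty}<\tfrac12,\qquad E(T_0,0)<1,
\end{equation}
then \eqref{eq:boot} holds. Furthermore, for $T_0\le t\le t'\le T_1$ and every
interval $I$ of length one,
\begin{gather}
\|v_y\|\lesssim t^{1-\alpha+\delta},\qquad
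\|\rho(t')-\rho(t)\|_{L^\infty}\lesssim t^{-\frac18},\label{eq:c1}\\
\|\bar vLv\|_{L^1(I)}\lesssim t^{1-\delta},\qquad
\|\im(\bar vLv)\|\lesssim t^{\frac54-\alpha+2\delta}+t^{\frac13}.\label{eq:c2}
\end{gather}
\end{lemma}

\begin{proof}
The norm $\|v(t)\|$ is constant. By continuity, it is enough to assume
\eqref{eq:boot} on an initial subinterval and to prove that the last two
inequalities in \eqref{eq:boot} are strict there.

By Lemma \ref{lem:N}, the integral of $t^{-1/2}\mu N$ over a dyadic interval
$t\sim T$ is $O(T^{\frac12-\frac52\delta})$. Integrating \eqref{eq:dE}, we get
\[
\cE(t)\le1+\Big(1-\frac{\delta}{4\beta}\Big)t^\beta+Ct^{\beta-\delta}<t^\beta
\]
provided that $T_0$ is large.

Let $M=1+\sup_t\|\rho_y(t)\|$, the supremum being taken on the subinterval. We
have $|n_yv|\le|\rho_y|$. By \eqref{eq:v} and Lemma \ref{lem:origin},
\[
\frac{d}{dt}\langle Lv,v\rangle\le\int|q_t|\rho\,dy
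+2t^{-\alpha}\|n_yv\|\|v_y\|\lesssim\mu^2t^{-2}+Mt^{-\alpha}\|v_y\|.
\]
Since $\langle Lv,v\rangle=\|v_y\|^2+O(1)$, it follows that
$\|v_y\|\lesssim Mt^{1-\alpha+\delta}$. The continuity equation
\begin{equation}\label{eq:cont}
\rho_t=-2t^{-2}\partial_y\im(\bar vv_y)=2t^{-2}\im(\bar vLv)
\end{equation}
and Lemma \ref{lem:bounds} show that, for $t\le t'\le2t$, the difference
$d=\rho(t')-\rho(t)$ satisfies
\[
\|d\|_{\dot H^{-1}}\lesssim Mt^{-\alpha+\delta},\qquad
\|d\|_{\dot H^2}\lesssim t^{\frac14}.
\]
By interpolation, and since $\alpha\ge\frac12+32\delta$,
\begin{align*}
\|d_y\|&\le\|d\|_{\dot H^{-1}}^{1/3}\|d\|_{\dot H^2}^{2/3}\lesssim M^{\frac13}t^{-\delta},\\
\|d\|_{L^\infty}&\lesssim\|d\|_{\dot H^{-1}}^{1/2}\|d\|_{\dot H^2}^{1/2}
\lesssim M^{\frac12}t^{-\frac18}.
\end{align*}
Summing the first bound over dyadic times gives $M\lesssim1+M^{1/3}$, so that
$M\lesssim1$. Summing the second then completes the proof of \eqref{eq:c1}. In
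particular $\rho\le\frac14+CT_0^{-1/8}<1$ for large $T_0$, which closes the
continuity argument.

Finally, $|Ua|\le|v_y|+|a_y|$ by \eqref{eq:gauge}, and hence
\begin{align*}
|\bar vLv|&\lesssim|w|+|U_y|+|v_y|^2+|a_y|^2,\\
|\im(\bar vLv)|&\lesssim|w|+|U_y|+|a_y|(|v_y|+|a_y|).
\end{align*}
Now \eqref{eq:c2} follows from Lemma \ref{lem:bounds} and \eqref{eq:c1}.
\end{proof}

\noindent\textit{Decay.} Fix $T_0$ as in Lemma \ref{lem:close}, and let
$u_0\ne0$ and $\epsilon\le1$. The solution of \eqref{eq:NLS} is global and
bounded in $H^1$, by conservation of mass and energy. Since $p>2$, we have
$\||u|^{p-1}u\|_{\Sigma_2}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{\Sigma_2}$. So
the usual persistence of regularity \cite{Caz} gives
$u\in C([1,\infty),\Sigma_2)$ and $\|u(t)\|_{\Sigma_2}\le C(T_0)\epsilon$ for
$t\le T_0$. This proves \eqref{eq:decay} for $t\le T_0$.

Choose $C_1$, independent of $\epsilon$, so large that the profile $v$ of
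$u/(C_1\epsilon)$ satisfies \eqref{eq:start}. Then choose $\epsilon_0$ so that
$\gamma=|\lambda|(C_1\epsilon)^{p-1}\le1$. The function $u/(C_1\epsilon)$ solves
\eqref{eq:reg} with $\varsigma=0$.

Given $T_1$, solve \eqref{eq:reg} with $\varsigma\to0$ and with Schwartz data
at time $T_0$ converging to $u(T_0)/(C_1\epsilon)$ in $\Sigma_2$. The
nonlinearity is smooth, so these solutions are global and Schwartz valued. They
are bounded in $\Sigma_2$ on $[T_0,T_1]$ for the reason given above, and they
converge to $u/(C_1\epsilon)$ in $L^2$ by Gronwall's lemma. Their profiles thus
converge to $v$ uniformly in $y$ and weakly in $H^2$. Therefore
$\|v\|_{L^\infty}\le1$, \eqref{eq:c1} and \eqref{eq:c2} pass to the limit. As
$T_1$ is arbitrary, they hold on $[T_0,\infty)$, and \eqref{eq:decay} follows.

\medskip
\noindent\textit{Modified scattering.} Let
$\Psi(t,y)=\gamma\int_1^t\tau^{-\alpha}\rho(\tau,y)^\alpha d\tau$, so that
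$\Theta(t,x)=-\Psi(t,x/t)$. By \eqref{eq:v} with $\varsigma=0$, the function
$z=e^{i\Psi}v$ satisfies $z_t=-it^{-2}e^{i\Psi}Lv$. Hence
\[
|\partial_t(|z|z)|\le2t^{-2}|\bar vLv|.
\]
By \eqref{eq:c2} the right hand side is integrable in time for almost every
$y$. So $z(t,y)$ converges almost everywhere to a limit $z_\infty(y)$. By
\eqref{eq:c1}, $\rho_\infty=|z_\infty|^2$ satisfies
$\|\rho(t)-\rho_\infty\|_{L^\infty}\lesssim t^{-1/8}$.

Let $\chi\in C_0^\infty(\R)$ with $\chi(0)=1$. From \eqref{eq:cont} and
\eqref{eq:c1} we get
\[
\int\chi(y/\ell)\,(\rho_\infty-\rho(T_0))\,dy=O(1/\ell).
\]
Letting $\ell\to\infty$ shows that $\|z_\infty\|=\|z(t)\|$. Together with the
convergence almost everywhere, this gives $z(t)\to z_\infty$ in $L^2$. Define
$u_+$ by $(2i)^{-1/2}\widehat u_+(y/2)=C_1\epsilon\,z_\infty(y)$. Then
\eqref{eq:modulus} holds, and \eqref{eq:scatt} follows from
\[
\big\|e^{it\triangle}u_+-(2it)^{-\frac12}e^{\frac{ix^2}{4t}}
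\widehat u_+(x/2t)\big\|\to0.
\]

If $p>9/4$, that is $\alpha>5/8$, we also require $\delta<\alpha-5/8$. By
\eqref{eq:cont} and \eqref{eq:c2},
$\|\rho(t)-\rho_\infty\|\lesssim t^{\frac14-\alpha+2\delta}+t^{-\frac23}$.
Hence $t^{-\alpha}\|\rho(t)-\rho_\infty\|$ is integrable. Since
$|\rho^\alpha-\rho_\infty^\alpha|\le\rho_\infty^{\alpha-1}|\rho-\rho_\infty|$,
the function $\Psi-\gamma\rho_\infty^\alpha\int_1^t\tau^{-\alpha}d\tau$ has a
finite limit almost everywhere on $\{\rho_\infty>0\}$. We absorb this limit in
the phase of $\widehat u_+$ and conclude by dominated convergence.\qed

\section{Proof of Proposition \ref{prop:energy}}\label{sec:energy}

Fix an interior time $t$ at which $\cE$ is differentiable, and a minimizer $U$
at that time. Extend $U$ to nearby times as an affine function of time, with
derivative at time $t$ given by
\begin{equation}\label{eq:Udot}
\dot U=-2UU_y-g\,\partial_yr^{2\alpha}+c_0.
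\end{equation}
Here $c_0=g\,\partial_yr^{2\alpha}|_{y=0}$ if $V\ne0$, and $c_0=0$ if $V=0$. By
Lemma \ref{lem:min} the extension is admissible. Its energy is at least $\cE$,
with equality at time $t$. So it suffices to estimate the derivative of
$E(t,U(t))$ at time $t$. All the formulas below refer to that time, and the
integrations by parts are justified by Lemma \ref{lem:min}.

Let $\cD=t^2\partial_t+2U\partial_y$. We shall use
\begin{equation}\label{eq:D}
t^2\frac{d}{dt}\int F\,dy=\int(\cD F+2U_yF)\,dy,\qquad
\cD F_y=(\cD F)_y-2U_yF_y.
\end{equation}
From \eqref{eq:v}, \eqref{eq:gauge} and \eqref{eq:Udot} we obtain
\begin{equation}\label{eq:Da}
\cD a=-iw-U_ya-iRa,\qquad\cD\rho=2\im(\bar aw)-2U_y\rho,
\end{equation}
where, up to a real constant, $R=g(n-r^{2\alpha})+c_0y$.

We call a quantity \emph{negligible} if its modulus is
$\lesssim t^{1+\beta-\delta}+t^{3/2}\mu N$. We write $A\preceq B$ if $A\le B$
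up to a negligible quantity. Our goal is
\begin{equation}\label{eq:goal}
t^2\frac{d}{dt}E(t,U(t))\preceq\Big(\beta-\frac\delta4\Big)t\,\cE(t),
\end{equation}
which implies \eqref{eq:dE}. Set $e=G^2+mU_{yy}^2+\omega U_y^2+|a_y|^2$. By
\eqref{eq:boot} and \eqref{eq:b1}, $\int e\,dy\lesssim t^\beta$.

\begin{lemma}\label{lem:negl}
The integrals in $y$ of the following functions are negligible:
\begin{itemize}
\item[(i)] $\big(|U_y|+|a_y|^2/r^2+g\theta^{2\alpha}+|c_0|\big)e$;
\item[(ii)] $|U_{yy}||a_y|G$ and $mU_{yy}^2|w|/r$;
\item[(iii)] $|U_{yy}|\big(|q||a||a_y|+|q_y|\rho\big)$;
\item[(iv)] $\big(|\dot q|+|Uq_y|+t|q|\big)|a||w|$.
\end{itemize}
Moreover
\begin{equation}\label{eq:R}
|R_y|\lesssim g\theta^{2\alpha}|a_y|/r+|c_0|,\qquad
|R_{yy}a|\lesssim g\theta^{2\alpha}G.
\end{equation}
\end{lemma}

\begin{proof}
We have $g\theta^{2\alpha}\le t^{2-2\alpha+4\delta}$. By Lemma
\ref{lem:origin},
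$|c_0|\lesssim g\theta^{2\alpha-2}\mu^2/t\le t^{2-2\alpha+3\delta}$. Together
with \eqref{eq:b2} and \eqref{eq:b3}, this shows that the coefficient of $e$ in
(i) is $O(t^{1-\delta})$. The two functions in (ii) are at most
$e|a_y|/\sqrt m$ and $e\sqrt m|U_{yy}|/r$, and we apply \eqref{eq:b2} and
\eqref{eq:b4}.

For (iii) and (iv) we may assume (H). Lemma \ref{lem:origin} gives
$r\lesssim\theta\jb x^2$. So by \eqref{eq:b4} and \eqref{eq:m},
\[
|U_{yy}|\lesssim t^{2-\frac\alpha2}r^\alpha\lesssim t^{2-\alpha+2\delta}\jb x^2.
\]
The other factor in (iii) is $O(t\mu^2\jb x^{-4})$. The integral is therefore
$O(t^{2-\alpha+5\delta})$, and $2-\alpha+5\delta\le1+\beta-\delta$.

Since $|U|\lesssim|x|$, the first factor in (iv) is $O(t^3\jb x^{-10})$. By
Lemma \ref{lem:origin} and \eqref{eq:wLv}, the integral is bounded by a
constant times
\[
t^2\mu\int\jb{ty}^{-8}\big(|Lv|+\mu\jb{ty}^4\big)dy
\lesssim t^{\frac32}\mu N+t\mu^2.
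\]

To prove \eqref{eq:R}, write
$n-r^{2\alpha}=h(\rho)=(\rho+\varsigma t)^\alpha-(\rho+\theta^2)^\alpha$. Then
$|h'|+\rho|h''|\lesssim\rho^{\alpha-1}\theta^2/r^2$. This is immediate for
$\rho\le\theta^2$, and follows from the mean value theorem for
$\rho\ge\theta^2$. Since $\frac12\le\alpha\le1$, we deduce
\[
|a|\,(|h'|+\rho|h''|)\lesssim\theta^2r^{2\alpha-3}\le\theta^{2\alpha}/r.
\]
We conclude with the chain rule, using $|\rho_y|\le2|a||a_y|$ and
$|\rho_{yy}|\lesssim rG$.
\end{proof}

We now differentiate the terms of \eqref{eq:energy}. The leading contributions
of the first two cancel each other.

\begin{lemma}\label{lem:top}
We have
$t^2\frac{d}{dt}\int\big(|w|^2+mU_{yy}^2+\omega U_y^2\big)dy\preceq0$.
\end{lemma}

\begin{proof}
We apply $L$ to the first equation in \eqref{eq:Da}, and use
\[
[\cD,L]=\dot q+2Uq_y+4U_y\partial_y^2+2U_{yy}\partial_y
\]
together with $a_{yy}=qa-w$. The result is
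\begin{align*}
\cD w={}&-iLw-iRw+U_{yyy}a-5U_yw+4U_{yy}a_y\\
&+i(2R_ya_y+R_{yy}a)+(\dot q+2Uq_y+4U_yq)a.
\end{align*}
Multiply by $2\bar w$, take the real part and integrate. The first two terms
give zero. All the terms after $U_{yyy}a$ are negligible, by (i), (ii), (iv),
\eqref{eq:R} and $|U_y|\lesssim t$. By \eqref{eq:rhoyy},
\[
2\int U_{yyy}\re(a\bar w)\,dy
=\int U_{yy}\rho_{yyy}\,dy-2\int U_{yy}\,(|a_y|^2+q\rho)_y\,dy,
\]
and the last integral is negligible by (ii) and (iii). In view of \eqref{eq:D},
\begin{equation}\label{eq:top1}
t^2\frac{d}{dt}\int|w|^2dy\preceq\int U_{yy}\rho_{yyy}\,dy.
\end{equation}

Next, \eqref{eq:Udot} and \eqref{eq:D} give
\[
\cD U_y=-2U_y^2-g\,\partial_y^2r^{2\alpha},\qquad
\cD U_{yy}=-6U_yU_{yy}-g\,\partial_y^3r^{2\alpha}.
\]
By the definition of $m$,
\begin{align*}
2mg\,\partial_y^3r^{2\alpha}
&=\rho_{yyy}+3(\alpha-1)\frac{\rho_y\rho_{yy}}{r^2}
+(\alpha-1)(\alpha-2)\frac{\rho_y^3}{r^4}\\
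&=\rho_{yyy}+O(|a_y|G).
\end{align*}
Since $\theta$ and $1/g$ decrease in time and $\alpha\le1$, \eqref{eq:Da} yields
\[
\cD m\le(1-\alpha)\frac{m}{r^2}\,\cD\rho\le2m\Big(\frac{|w|}{r}+|U_y|\Big).
\]
Hence, by (i) and (ii),
\begin{equation}\label{eq:top2}
t^2\frac{d}{dt}\int mU_{yy}^2\,dy\preceq-\int U_{yy}\rho_{yyy}\,dy.
\end{equation}

Finally, $\omega$ is decreasing and
$|\partial_y^2r^{2\alpha}|\lesssim r^{2\alpha-1}G\lesssim G$. Therefore
\[
t^2\frac{d}{dt}\int\omega U_y^2\,dy\preceq Cg\sqrt\omega\int e\,dy\preceq0,
\]
because $g\sqrt\omega\le t^{1-2\delta}$. We add this to \eqref{eq:top1} and
\eqref{eq:top2}.
\end{proof}

It remains to treat the quartic term $\cI=\int r^{-2}|a_y|^4dy$. It is the only
source of growth, and here the value of the constant matters.

\begin{lemma}\label{lem:quartic}
We have
$\dot\cI\preceq(\frac12-2\delta)\,t\,\big(\cI+3\,\cI^{1/2}\|w\|\big)$.
\end{lemma}

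\begin{proof}
By \eqref{eq:D} and $t^2\partial_t\theta^2=-(1-4\delta)t\theta^2$,
\begin{align*}
\dot\cI={}&\int\Big(4\frac{|a_y|^2}{r^2}\re(\bar a_y\cD a_y)
-\frac{|a_y|^4}{r^4}\cD\rho+2U_y\frac{|a_y|^4}{r^2}\Big)dy\\
&+(1-4\delta)\,t\int\frac{\theta^2|a_y|^4}{r^4}\,dy.
\end{align*}
In the first line we substitute \eqref{eq:Da} and
\[
\cD a_y=-iw_y-3U_ya_y-U_{yy}a-iR_ya-iRa_y,
\]
and we integrate by parts the term containing $w_y$. The term $-iRa_y$ gives
zero. The resulting integrand is bounded by a constant times
\[
\frac{|a_y|^2}{r^2}|w|\,(G+|qa|)+|U_y|G^2+|U_{yy}||a_y|G+|R_y||a_y|G.
\]
So the first line is negligible, by Lemma \ref{lem:negl} and
$|a_y|^2/r^2\lesssim t$.

For the second line we expand the identity
$\int\partial_y\big(r^{-2}|a_y|^2\re(\bar aa_y)\big)dy=0$. It gives
\[
\cI\le2\int\frac{|a_y|^2(\re\bar aa_y)^2}{r^4}\,dy
+3\int\frac{|a_y|^2|a||a_{yy}|}{r^2}\,dy.
\]
Now $(\re\bar aa_y)^2\le(r^2-\theta^2)|a_y|^2$ and
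$|a||a_{yy}|/r\le|w|+|q|\rho/r$. With \eqref{eq:b1} we arrive at the Hardy type
inequality
\[
2\int\frac{\theta^2|a_y|^4}{r^4}\,dy\le\cI+3\,\cI^{\frac12}\big(\|w\|+Ct^\delta\big).
\]
The lemma follows, since
$t^{1+\delta}\cI^{1/2}\lesssim t^{1+\frac\beta2+\delta}$ is negligible.
\end{proof}

\noindent\textit{Proof of Proposition \ref{prop:energy}.} By \eqref{eq:energy},
$\delta^2\cI\le\cE$ and $2\delta\,\cI^{1/2}\|w\|\le\cE$. Hence Lemmas
\ref{lem:top} and \ref{lem:quartic} give
\[
t^2\frac{d}{dt}E(t,U(t))\preceq
\Big(\frac12-2\delta\Big)\Big(1+\frac32\delta\Big)t\,\cE
\le\Big(\beta-\frac\delta4\Big)t\,\cE,
\]
which is \eqref{eq:goal}.\qed

\end{document}
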